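\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newenvironment{st}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\title{On the wave map problem in high dimensions without smallness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge4$ and let $N$ be any compact Riemannian manifold. We prove that a wave map from $\R\times\R^n$ to $N$ which stays bounded in the critical norm $\dot H^{n/2}\times\dot H^{n/2-1}$ is global and scatters, however large the bound. No symmetry or curvature condition is imposed. We also obtain global existence and uniqueness for data of arbitrary critical norm whose individual dyadic pieces are sufficiently small.
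\end{abstract}

\maketitle

\section*{0. Introduction}

Wave maps are the Lorentzian counterpart of harmonic maps. For a map $u$ defined on $\R\times\R^n$, scaling singles out the norm $\|\p u(t)\|_{\dot H^{n/2-1}}$, where $\p=(\p_t,\nabla)$. The Cauchy problem is well understood when this norm is small. Tao \cite{T1} treated spheres for $n\ge5$, and Klainerman and Rodnianski \cite{KR} treated more general targets. Nahmod, Stefanov and Uhlenbeck \cite{NSU} proved global existence and uniqueness for $n\ge4$ and compact groups or symmetric spaces, while Shatah and Struwe \cite{SS} did so for targets of bounded geometry. The small data theory was later extended to $n=2,3$ by Tao \cite{T2}, Krieger \cite{Kr} and Tataru \cite{Ta}, and uniqueness was made unconditional for $n\ge4$ by Masmoudi and Planchon \cite{MP}.

For $n=2$ the critical norm is the energy, and there is a large data theory; see \cite{ST1,ST2,KS}. For $n\ge3$ the norm is not conserved, and smooth solutions can break down \cite{Sh,CST}. One then asks whether growth of the critical norm is the only obstruction to global existence. The closest result known to us is that of Dodson and Lawrie \cite{DL}, who answer this for corotational maps from $\R\times\R^3$ to $\mathbb S^3$ or $\mathbb H^3$. Their method, like that of Duyckaerts, Kenig and Merle \cite{DKM1} for focusing power nonlinearities, is radial. For such nonlinearities without symmetry, \cite{DKM2} excludes finite time blow-up of solutions with precompact trajectory.

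We answer the question without symmetry, in every dimension covered by \cite{NSU} and for every compact target. The class of solutions is defined in section 1.

\begin{st}{(0.1) Theorem}
Let $n\ge4$ and let $N$ be compact. For every $M$ there is $\Lambda(M)<\infty$ such that every solution on an interval $I$ satisfies
\[
\sup_{t\in I}\|\p u(t)\|_{\dot H^{n/2-1}}\le M\quad\Longrightarrow\quad
\Big(\sum_{k\in\Z}\|P_k\p u\|^2_{L^2_tL^{2n}_x(I\times\R^n)}\Big)^{1/2}\le\Lambda(M).
\]
If a smooth solution has maximal forward interval $[0,T)$, then either $\limsup_{t\to T}\|\p u(t)\|_{\dot H^{n/2-1}}=\infty$, or $T=\infty$ and the solution scatters in the sense of Theorem (7.1).
\end{st}

\begin{st}{(0.2) Theorem}
For every $M$ there is $\eps>0$ such that all data with
\[
\|\p u(0)\|_{\dot H^{n/2-1}}\le M,\qquad \sup_k\|P_k\p u(0)\|_{\dot H^{n/2-1}}\le\eps
\]
launch a unique global solution. It is bounded in the critical norm, and is smooth if the data are.
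\end{st}

By the examples of blow-up, the first alternative in (0.1) does occur. For $n=2$ the theorem is false, because of harmonic spheres. We leave open the case $n=3$, where the $L^2_t$ Strichartz estimate that we use fails. The function $\Lambda$ is not effective.

The proof follows the compactness and rigidity scheme of Kenig and Merle \cite{KM}, and each half has its own difficulty. First, the Coulomb gauge of \cite{NSU} requires small curvature, and waves of different frequencies do not decouple. We use instead a version of the gauges of \cite{T1,ST1}, in which the equation becomes a covariant Dirac system. A Bessel inequality for this system takes the place of the profile decompositions of \cite{BG,KS}. Second, the virial identity has no sign, so it cannot by itself exclude a localized oscillating map. We show that a minimal counterexample is smooth and decays fast enough to have a centre of energy, and hence travels along a line. In its rest frame, a Carleman estimate for time averages shows that it is static in the mean. The virial identity then applies.

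Several other ideas are borrowed. Frequency envelopes are from \cite{T1}, and the dispersion criterion (3.3)(iii) is an analogue of the main result of \cite{ST1}. The distinction between timelike and null motion, and the comparison of forward and backward exterior cones, go back to Killip and Visan \cite{KV} and to Dodson, Lawrie, Mendelson and Murphy \cite{DLMM}. Lemma (4.1) uses Klainerman's vector fields. Convex Carleman weights are a standard tool against embedded eigenvalues \cite{KoT}; for unique continuation of waves from infinity see \cite{ASS}.

Section 1 constructs the gauge and section 2 proves the multiplication estimates. Section 3 derives a priori bounds. Section 4 produces a minimal counterexample, section 5 proves that it decays, and section 6 excludes it. In section 7 we deduce the two theorems. The Appendix contains a lemma on cutting off data and the Carleman estimate.

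\section*{1. The equation and a gauge for large maps}

Embed $N$ isometrically in $\R^L$, with second fundamental form $\mathrm{II}$ and nearest point projection $\pi$. The equation is
\[
\p_t^2u-\Delta u=\mathrm{II}(u)(\p_tu,\p_tu)-\sum_i\mathrm{II}(u)(\p_iu,\p_iu).
\]
We write $\|\cdot\|$ for the norm of $\dot H^{n/2-1}\subset L^n$. For a pair $f=(f_0,f_1)$ put $\p f=(f_1,\nabla f_0)$, and call $\|\p f\|$ its \emph{size}. \emph{Data} are $TN$-valued pairs of finite size. They are \emph{smooth} if $\p f\in\dot H^s$ for all $s\ge n/2-1$. We write $u[t]=(u(t),\p_tu(t))$.

For $h\in\R$, let $P_{\le h}$ be the usual smooth cutoff to $|\xi|\le2^{h+1}$, equal to the identity on $|\xi|\le 2^h$. Let $P_k=P_{\le k}-P_{\le k-1}$, and let $\tilde P_k$ be a slightly wider annular cutoff. Put
\[
s_k=\|P_k\p u\|_{L^2_tL^{2n}_x(I\times\R^n)},\qquad S(I)^2=\sum_ks_k^2 .
\]
A \emph{solution} on $I$ is an $N$-valued distributional solution whose size $\sup_I\|\p u(t)\|$ is finite and for which $S$ is finite on compact subintervals. Implicit constants may depend on $n$, $N$ and a bound $M$ for the size.

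We use four standard facts.

(F1) By the classical energy method, smooth data have a smooth solution, which continues as long as $\|\p u\|+\|\p u\|_{L^\infty}$ stays bounded.

(F2) The equation bounds $\p^2u$ in $L^\infty_tL^{n/2}_x$. Hence a sequence of solutions $u^\nu$ with bounded size and locally bounded $S$ has a subsequence with a \emph{weak limit} $v$. This is a solution on the limiting interval, and $\p u^\nu(t^\nu)\rightharpoonup\p v(t)$ whenever $t^\nu\to t$. Also $P_k\p u^\nu\to P_k\p v$ locally uniformly. Size and $S$ are lower semicontinuous.

(F3) Solutions lie in $H^2_{loc}$, so they obey the local conservation laws for energy and momentum.

(F4) Two solutions whose data agree on a ball agree on its domain of dependence. This is the argument of \cite{SS}. Since $\mathrm{II}$ is normal to $N$, the difference $w=u-v$ satisfies $|\Box w\cdot\p_tw|\ls(|\p u|+|\p v|)^2|w||\p w|$. One applies Gronwall's inequality on the cone, using $H^1\subset L^{2n/(n-2)}$ and $\p u,\p v\in L^2_tL^{2n}_x$.

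\smallskip
Extend the orthogonal projection onto $TN$ to a compactly supported smooth symmetric matrix function $\Pi$ on $\R^L$. The one-form $\Theta=[\Pi,d\Pi]$ is antisymmetric, and $d+\Theta$ induces the Levi-Civita connection on $TN$. Let $\mathcal F$ be its curvature on $\R^L$. Set $u^h=P_{\le h}u$ and $\dot u^h=\p_hu^h$.

Let $\Gamma_i=dx^i\wedge{}+\iota_{\p_i}$ act on the exterior algebra of $\R^n$. These matrices are symmetric, and $\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=2\delta_{ij}$. So $H=\sum\Gamma_i\p_i$ is skew-adjoint and $H^2=\Delta$. We identify $\p u$ with the $\R^L$-valued form $\p_tu+\sum\p_iu\,dx^i$.

\begin{st}{(1.1) Theorem}
For every solution there are orthogonal matrices $U^h(t,x)$ and antisymmetric matrices $A^h_\alpha(t,x)$, $0\le\alpha\le n$, with $\p+A^h=U^h\big(\p+\Theta(u^h)\p u^h\big)(U^h)^{-1}$, such that
\[
\p_hU^h=U^h\,\Theta(u^h)\dot u^h,\qquad
\p_hA^h_\alpha=U^h\,\mathcal F(u^h)(\dot u^h,\p_\alpha u^h)\,(U^h)^{-1},\tag{1.2}
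\]
and $|\nabla^aU^h|\ls_a2^{ah}$, $|A^h|\ls2^h$. They have limits $U,A$ as $h\to\infty$, and $\Psi=U\p u$ satisfies
\[
(\p_t-H)\Psi=\bA\Psi,\qquad \bA=\sum_i\Gamma_iA_i-A_0 .\tag{1.3}
\]
\end{st}

\begin{proof}
Solve the first equation of (1.2) with $U^{h_0}=\mathrm{Id}$. Differentiating it and using orthogonality gives $|\nabla^aU^h|\ls 2^{ah}$ and $|\p_tU^h|\ls2^h$, uniformly in $h_0$. So we may pass to a locally uniform limit along a sequence $h_0\to-\infty$. When two solutions are compared, we use the same sequence for both.

In this gauge the $h$-component of the connection pulled back by $(h,t,x)\mapsto u^h(t,x)$ vanishes. Thus $\p_hA^h_\alpha$ is a curvature component, which is the second formula. The limits $h\to\infty$ exist since $\|\p_hU^h\|_{L^n}+\|\p_hA^h\|_{L^{n/2}}\ls2^{-h}$. With $D=\p+A$ and $\psi_\alpha=U\p_\alpha u$ we have $D_\alpha\psi_\beta=D_\beta\psi_\alpha$ and $D_t\psi_0=\sum D_i\psi_i$. Together these say $D_t\Psi=\sum\Gamma_iD_i\Psi$.
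\end{proof}

We define $\bA^h$ from $A^h$ in the same way, with $\bA^{-\infty}=0$. These matrices are antisymmetric. We write $\Psi_k=P_k\Psi$.

\section*{2. Envelopes and multiplication estimates}

Fix $\theta=1/(100n)$ and $\sigma=n/2-1/4$, and put $e_k=\min(2^{\sigma k},2^{-10k})$.

\begin{st}{(2.1) Definition}
A bounded nonnegative sequence $c$ is an envelope if $c_je_{k-j}\le c_k$ for all $j,k$. It is flat if $c_j\le2^{\theta|j-k|/2}c_k$.
\end{st}

Constants and $e$ are envelopes. A sequence in $\ell^1$, $\ell^2$ or $\ell^\infty$ lies below a flat envelope of comparable norm.

For $W=L^q_tL^r_x$ put $\kappa_W=1/q+n/r$ and $|f|_{W,k}=2^{k(\kappa_W-1)}\|f\|_W$. We also use the scale invariant quantities
\[
|f|_k=2^{k(n/2-1)}\|f\|_{L^2},\quad |f|_{k,\mathcal O}=|1_{\mathcal O}f|_k,\quad |G|_{*,k}=2^{k(n/2-1)}\|G\|_{L^1_tL^2_x}.
\]
We say that $c$ \emph{controls} $f$ in $W$ if $|P_kf|_{W,k}\le c_k$ for all $k$. At a fixed time the norm $|\cdot|_k$ is meant, and $c$ controls a pair $f$ if it controls $\p f$. The spaces we need are these.
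\[
\begin{array}{c|cccc}
W&E&X&Y&Z\\ \hline
(1/q,1/r)&(0,\frac12)&(\frac12,\frac1{2n})&(1-\theta)(\frac12,\frac1{2n})&(\theta,\frac12-\theta+\frac\theta n)\\
\kappa_W&n/2&1&1-\theta&n/2-(n-2)\theta
\end{array}
\]
The space $Z$ interpolates between $E$ and $X$, and $Y$ between $X$ and $L^\infty_{t,x}$. Juxtaposition, as in $YZ$, denotes the space containing products by H\"older's inequality. Put $a_k=|P_k\p u|_{E,k}$ and
\[
b_k=\sup_j2^{-\theta|j-k|/2}\big(2^{-j}\|P_j\p u\|_{L^\infty_{t,x}}\big)^\theta,\qquad
d_k=\sup_j2^{-\theta|j-k|/2}|P_j\p u|_{Y,j}\le S^{1-\theta}b_k .
\]

The following summation rule will be used repeatedly. Suppose $\|\nabla^ag^h\|_W\ls_a2^{h(a-\kappa)}\gamma_h$ for all $a\ge0$. Suppose also that $\gamma_h\ls2^{\kappa'(h-j)}\gamma_j$ for $h\ge j$, with $\kappa'<\kappa$, and $\gamma_h\ls 2^{C(j-h)}\gamma_j$ for $h\le j$. Then $\|P_jg^h\|_W\ls\min(1,2^{a(h-j)})2^{-h\kappa}\gamma_h$, so
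\[
\Big\|\int P_jg^h\,dh\Big\|_W+\Big\|\int_{-\infty}^j(1-P_{\le j})g^h\,dh\Big\|_W+\int_j^\infty\|g^h\|_W\,dh\ls2^{-j\kappa}\gamma_j.\tag{2.2}
\]
For example, let $F$ be smooth and $f$ bounded. Apply (2.2) to $g^h=F'(f^h)\dot f^h$, with $\kappa=n/2>\sigma$. It shows that an envelope controlling $\nabla f$ also controls $\nabla F(f)$, up to a constant.

\begin{st}{(2.3) Lemma}
(a) Let $V$ be a bounded matrix function with $\|P_jV\|_{L^\infty_tL^2_x}\ls2^{-jn/2}$, for instance $U$ or $U^{-1}$. For $q,r\ge2$,
\[
|P_k(Vf)|_{W,k}\ls\sum_j2^{-|j-k|/2}|P_jf|_{W,j}.
\]
(b) Let $W$ be $E$ or $Z$. If an envelope $c$ controls $\p u$ in $W$, then $|\Psi_k-U^kP_k\p u|_{W,k}\ls b_kc_k$.

Both statements also hold at a fixed time.
\end{st}

\begin{proof}
(a) The bound on $P_jU$ follows from (1.2) and (2.2). For $|j-k|\le3$ use $V\in L^\infty$. For $j<k-3$ put $\tilde P_kV$ in $L^\infty_tL^r_x$ and $P_jf$ in $L^q_tL^\infty_x$. This gains $2^{(j-k)(1-1/q)}$. For $j>k+3$ put $\tilde P_jV$ in $L^\infty_tL^2_x$ and apply Bernstein's inequality to the product. This gains $2^{(k-j)(n/2+\kappa_W-1)}$.

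(b) Let $p=2/(1-\theta)$. Then $\|\dot u^h\|_{L^p}\ls2^{-hn/p}b_h$. By (2.2) and Bernstein's inequality,
\begin{gather*}
\|P_jU\|_{L^p}\ls2^{-jn/p}b_j,\qquad\|P_jU\|_W\ls2^{-j\kappa_W}c_j,\\
\|U^k-P_{\le k-4}U\|_{L^\infty}+2^{-k}\|\nabla P_{\le k-4}U\|_{L^\infty}\ls b_k .
\end{gather*}
The last bound handles the low-high part of $P_k(U\p u)$, including the commutator with $P_k$. The high-low part is $O(b_kc_k)$ by the second bound and $\|P_{\le k}\p u\|_{L^\infty}\ls2^kb_k$. By the first bound, the high-high part is at most a multiple of $\sum_{j\ge k-3}2^{(k-j)(\kappa_W+n/p-1)}b_jc_j\ls b_kc_k$.
\end{proof}

\begin{st}{(2.4) Proposition (Main estimate)}
Let an envelope $c$ control $\p u$ in $Z$. For $m\ge10$ put $G_k=P_k(\bA\Psi)-\bA^{k-m}\Psi_k$, and let $1/p_0=1/2+1/n-\theta$. Then
\[
|G_k|_{*,k}+2^{k(n/2-n\theta)}\|G_k\|_{L^1_tL^{p_0}_x}\ls2^md_k^2c_k .\tag{2.5}
\]
If $c$ controls $\p u$ in $E$, then
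\[
|P_k(\bA\Psi)|_{E,k}\ls2^kb_k^2c_k.\tag{2.6}
\]
Finally, with $F^h$ the curvature of $A^h$,
\[
\|\p_hA^h\|_{L^1_tL^\infty_x}\ls\sum_{j\le h+2}2^{(j-h)/2}s_j^2,\qquad\|F^h\|_{L^1_tL^\infty_x}\ls2^hS^2.\tag{2.7}
\]
\end{st}

\begin{proof}
We have $|\p_hA^h|\ls|\dot u^h||\p u^h|$, $|F^h|\ls|\p u^h|^2$ and $\|P_j\p u\|_{L^2_tL^\infty_x}\ls2^{j/2}s_j$. This gives (2.7).

By Lemma (2.3), multiples of $c$ and $d$ control $\Psi$ in $Z$ and $Y$ respectively. Hence $\|\p u^h\|_Y+\|P_{\le h}\Psi\|_Y\ls2^{\theta h}d_h$. In (1.2) put $\p u^h$ in $Y$, and $\dot u^h$ in $Z$ or $Y$. Each derivative costs $2^h$, and $\kappa_Z-2\theta>\sigma$. So (2.2) gives
\[
\|P_jA\|_{YZ}\ls2^{j(\theta-\kappa_Z)}c_jd_j,\qquad
\|P_jA\|_{YY}+\|A^j-P_{\le j}A\|_{YY}\ls2^{j(2\theta-1)}d_j^2 .
\]
Now $YYZ=L^1_tL^{p_0}_x$, and
\[
G_k=\sum_{j\ge k-3}P_k(P_j\bA\,P_{\le j+6}\Psi)+[P_k,P_{\le k-4}\bA]\tilde P_k\Psi+(P_{\le k-4}\bA-\bA^{k-m})\Psi_k .
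\]
After multiplication by $2^{k(n/2-n\theta)}$, the $j$th term of the sum has $L^1_tL^{p_0}_x$ norm $\ls2^{(k-j)(n/2-n\theta)}c_jd_j^2$. This is summable since $n/2-n\theta-\theta>\sigma$. For the commutator use $2^{-k}\|\nabla P_{\le k-4}A\|_{YY}\ls2^{k(2\theta-1)}d_k^2$. For the last term use $\|P_{\le k-4}A-A^{k-m}\|_{YY}\ls2^m2^{k(2\theta-1)}d_k^2$. The $L^1_tL^2_x$ bound follows from Bernstein's inequality, applied to the output in the first two terms and to $\Psi_k$ in the last.

For (2.6) replace $Z$ by $E$, $Y$ by $L^\infty_tL^{n/(1-\theta)}_x$, and $d$ by $b$. The displayed bounds on $P_jA$ hold as before. The triple product has spatial exponent at least $1$, since $n\ge4$. The sum over $j\ge k-3$ is treated as above, and the rest by $\|P_{\le k-4}A\|_{L^\infty}\ls2^kb_k^2$.
\end{proof}

\begin{st}{(2.8) Lemma}
Suppose an envelope $c$ controls $f$, and $f=0$ on the $d$-neighbourhood of a set $\mathcal O$. Then $|P_kf|_{k,\mathcal O}\ls(2^kd)^{-n}c_k$.
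\end{st}

\begin{proof}
Choose $q\in C_c^\infty(B(0,1))$ with $\hat q$ vanishing to order $2n+20$ at the origin and nonzero for $1/4\le|\xi|\le4$. Let $Q_k$ be convolution with $2^{kn}q(2^k\cdot)$. Then $|Q_kf|_k\ls c_k$. If $2^kd\ge2$, then $Q_kf=0$ on the $d/2$-neighbourhood of $\mathcal O$. Finally, $P_kf$ is the convolution of $Q_kf$ with a Schwartz kernel at scale $2^{-k}$.
\end{proof}

\section*{3. A priori bounds for the gauged system}

We have $(\p_t-H-\bA^{k-m})\Psi_k=G_k$, and $\bA^{k-m}$ is antisymmetric. So for $t_0\in I$,
\begin{gather*}
|\Psi_k|_{E,k}\le|\Psi_k(t_0)|_k+|G_k|_{*,k},\tag{3.1}\\
|\Psi_k|_{X,k}^2\ls\Big(1+\sum_{j\le k-m+2}s_j^2\Big)\big(|\Psi_k|_{E,k}+|G_k|_{*,k}\big)^2.\tag{3.2}
\end{gather*}
To obtain (3.2), use (2.7) to cut $I$ into intervals on which $\|A^{k-m}\|_{L^1_tL^\infty_x}\le1$. On each, apply the Strichartz estimate $|e^{tH}P_kf|_{X,k}\ls|P_kf|_k$. It is valid because $\frac12+\frac{n-1}{4n}<\frac{n-1}4$ for $n\ge4$; see \cite{KT}.

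An \emph{$\eps$-bubble} is a triple $(t,x,k)$ with $|P_k\p u(t,x)|\ge\eps2^k$. We count bubbles by
\[
\beta_\eps(I)=\sum_k2^k\,\big|\{t\in I:(t,x,k)\text{ is an $\eps$-bubble for some }x\}\big| .
\]
By the inequalities of Bernstein and Chebyshev, $\beta_\eps(I)\ls\eps^{-2}S(I)^2$.

\begin{st}{(3.3) Proposition}
Let $u$ be a solution on $I\ni t_0$ of size at most $M$.

(i) If $S(I)\le K$ and a flat envelope $c$ controls $u[t_0]$, then $C(M,K)c$ controls $\p u$ in $E$ and $X$.

(ii) Suppose $S(I)\le K$ and $b_k\le\eps(M,K)$ for $k>k_0$, where $k_0\ge-\infty$. If an envelope $c$ controls $u[t_0]$, and $c_k\ge1$ for $k\le k_0$, then $C(M,K)c$ controls $\p u$ in $E$ and $Z$.

(iii) There is $\eps=\eps(M)>0$ such that $S(I)^2\ls1+\beta_\eps(I)$.
\end{st}

\begin{proof}
In (i) and (ii) we may add a positive constant to $c$, and let it tend to zero at the end. Then the least $\lambda$ for which $\lambda c$ controls $\p u$ in the two spaces is finite. Take $m=10$.

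(i) Divide $I$ into intervals on which $S\le\delta$. On such an interval, (2.3)(a), (2.5), (3.1) and (3.2) give $\lambda\ls1+\delta^{2-2\theta}\lambda$. Choose $\delta=\delta(M)$ small and iterate.

(ii) For $k\le k_0$ the bound is trivial. For $k>k_0$, the same estimates with (2.3)(b) in place of (2.3)(a) bound the two norms of $P_k\p u$ by $C(M,K)(1+\eps\lambda)c_k$.

(iii) It suffices to find $\eps$ and $K_1$ such that $\beta_\eps(I)\le\eps$ implies $S(I)\le K_1$. By continuity we may assume $S(I)\le2K_1$. With $q=2/(1-\theta)$,
\[
|P_k\p u|_{Y,k}^q\le\int_I\|P_k\p u\|_{L^{2n}}^2\big(2^{-k}\|P_k\p u\|_{L^\infty}\big)^{\theta q}dt\ls\eps^{\theta q}K_1^2+\eps .
\]
Let $c$ be a flat envelope for $u[t_0]$ with $\|c\|_{\ell^2}\ls M$. If $\eps$ is small in terms of $M,K_1,m$, then (i) and (2.5) give $|G_k|_{*,k}\le c_k$. Now (3.1), (3.2) and (2.3)(a) yield
\[
s_k^2\le C(M)c_k^2\Big(1+\sum_{j<k}s_j^2+2^{-m/2}K_1^2\Big).
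\]
Take $2^{m/2}\ge K_1^2$. The discrete Gronwall inequality gives $S(I)\le C'(M)$, with $C'(M)$ independent of $K_1$. Choose $K_1=C'(M)$, then $m$, then $\eps$.
\end{proof}

We record the small data theorem of \cite{NSU,SS} in the form that we need.

\begin{st}{(3.4) Corollary}
There is $\eta_0>0$ such that data of size $\eta\le\eta_0$ have a unique global solution, whose size and $S(\R)$ are $O(\eta)$. If an envelope $c$ controls the data, then $Cc$ controls $\p u$ in $E$ and $Z$, and for all $t,t'$,
\[
|\Psi_k(t)-U^kP_k\p u(t)|_k+|\Psi_k(t)-e^{(t-t')H}\Psi_k(t')|_k\ls\eta^\theta c_k .\tag{3.5}
\]
\end{st}

\begin{proof}
For smooth data, the bounds on size and $S$ follow from (3.3)(i) by continuity. Part (ii), with $k_0=-\infty$ and $c_k=C\min(1,2^{-10k})$, keeps $\p u$ bounded. So the solution is global by (F1). General data are weak limits, as $h\to\infty$, of the smooth data
\[
\big(\pi(f_0^h),\ \Pi(\pi(f_0^h))f_1^h\big).\tag{3.6}
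\]
Here $f_0^h$ is uniformly close to $N$ by Poincar\'e's inequality. Flat envelopes are preserved up to a constant, by (2.2) and (2.3)(a). Now apply (F2) and (F4). The remaining statements follow from (3.3)(ii), (2.3)(b), (2.5) and (2.7).
\end{proof}

We say that $u[t]$ is \emph{$\eta$-small outside} a ball if it agrees there with data of size at most $\eta$. Suppose $u[t_0]$ is $\eta$-small outside $B(x_0,R)$, with $\eta\le\eta_0$. By (F4), $u$ then coincides on $\{|x-x_0|>R+|t-t_0|\}$ with a global solution of size $O(\eta)$. We refer to this as \emph{finite speed}.

\section*{4. A minimal counterexample}

\begin{st}{(4.1) Lemma}
Let $\phi$ solve $(\p_t-H-\bA^h)\phi=0$ on $I\ni0$, with $\phi(0)\in H^1$ supported in $B(0,R)$. Put $\mu=2^h(1+S(I)^2)$, or $\mu=0$ if $h=-\infty$. Then $\|\phi(t)\|_{L^2}$ is constant, $\phi(t)$ is supported in $B(0,R+|t|)$, and
\begin{gather*}
\|\nabla\phi(t)\|_{L^2}\ls\|\nabla\phi(0)\|_{L^2}+\mu\|\phi(0)\|_{L^2},\\
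\|(t\p_i+x_iH)\phi(t)\|_{L^2}\ls R\|\nabla\phi(0)\|_{L^2}+\big(1+(R+|t|)\mu\big)\|\phi(0)\|_{L^2}.
\end{gather*}
\end{st}

\begin{proof}
The system is symmetric hyperbolic with unit speed and antisymmetric potential. Let $D=\p+A^h$ and $\mathcal D=D_t-\sum\Gamma_jD_j$. Then $\mathcal DD_i\phi=O(|F^h||\phi|)$. Up to terms $O((|t|+|x|)|F^h||\phi|)$,
\[
\mathcal D(tD_i+x_iD_t)\phi=(D_i-\Gamma_iD_t)\phi=-\sum_{j\ne i}\Gamma_i\Gamma_jD_j\phi=-\tfrac12\mathcal D\Gamma_i\phi .
\]
Apply the energy inequality to $D_i\phi$ and to $(tD_i+x_iD_t+\frac12\Gamma_i)\phi$. Then use (2.7) and $|A^h|\ls2^h$.
\end{proof}

Measure the separation of two triples by $|k-k'|+2^{\max(k,k')}(|t-t'|+|x-x'|)$. Two sequences of triples are \emph{orthogonal} if their separation tends to infinity. To work \emph{in the frame} of a sequence is to translate and rescale so that each of its terms becomes $(0,0,0)$. We pass to subsequences freely.

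\begin{st}{(4.2) Proposition (Bessel inequality)}
Let $u^\nu$ be solutions on compact intervals $I_\nu$, with sizes at most $M+o(1)$ and $\sup_\nu S(I_\nu)<\infty$. Let $z_1^\nu,\dots,z_J^\nu$ be pairwise orthogonal sequences of $\eps$-bubbles, and let $v_i$ be the weak limit in the frame of $z_i^\nu$. Then $J\le C(M,\eps)$. If $J\ge2$, then $\|\p v_1(t)\|^2\le M^2-c(M,\eps)$ for all $t$. The positive constants $C$ and $c$ do not depend on the bound for $S$.
\end{st}

\begin{proof}
Let $\mathcal L$ be the Hilbert space of sequences $(\phi_k)$ with norm $(\sum|\phi_k|_k^2)^{1/2}$. We regard $\Psi^\nu(t)$ as the element $(\Psi^\nu_k(t))_k$. Fix any times $\tau^\nu\in I_\nu$. We shall construct unit vectors $\phi^{i,\nu}(\tau^\nu)$ that are asymptotically orthogonal and satisfy
\[
\liminf_\nu\langle\Psi^\nu(\tau^\nu),\phi^{i,\nu}(\tau^\nu)\rangle\ge c_0(M,\eps)>0.\tag{4.3}
\]
The bound on $J$ then follows from Bessel's inequality.

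\emph{The flows.} In each frame we may assume that $s_j^\nu$ converges for every $j$. The limit is in $\ell^2$. By (2.7), if $m_\nu\to\infty$ slowly enough, then in each frame and for each fixed $k$,
\[
\lim_{m\to\infty}\limsup_\nu\|A^{k-m}-A^{k-m_\nu}\|_{L^1_tL^\infty_x}=0 .
\]
Define $G_k^\nu$ with $m=m_\nu$. By (2.5), it is bounded in $L^1_tL^2_x$. Moreover, for any $\delta>0$ it is, for large $\nu$, the sum of a sequence bounded in $L^1_tL^{p_0}_x$ and a term of norm at most $\delta$ in $L^1_tL^2_x$.

Let $\phi^\nu$ solve $(\p_t-H-\bA^{k-m_\nu})\phi^\nu=0$, with fixed $C_c^\infty$ data at a bounded time in the frame. We claim that
\[
\lim_{T\to\infty}\limsup_\nu\sup_{|t|\ge T}\|\phi^\nu(t)\|_{L^{p_0'}}=0.\tag{4.4}
\]
By Lemma (4.1), $\phi^\nu(t)$ is bounded in $H^1$, and $2<p_0'<2n/(n-2)$. If (4.4) fails, the lemma of Lions \cite{L} provides $|t^\nu|\to\infty$ and $x^\nu$ with $\phi^\nu(t^\nu,x^\nu+\cdot)\rightharpoonup\Phi\ne0$. By the support property we may assume $x^\nu/t^\nu\to\ell$. Since $\mu\to0$, Lemma (4.1) gives $(\p_j+\ell_jH)\Phi=0$ for all $j$. So $\Phi$ is constant in the directions orthogonal to $\ell$. This is impossible for a nonzero $L^2$ function.

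\emph{The test functions.} Work in frame $i$. Since $v_i$ has an $\eps$-bubble, Corollary (3.4) gives $\|\p v_i(t)\|\gtrsim\min(\eps,\eta_0)$ for all $t$. By (3.3)(i), $\sum_ka_k(v_i)^2<\infty$. At any given time, a subsequence of $U^\nu$ converges almost everywhere to some $U^\infty$, to which (2.3)(a) applies, and $\Psi^\nu\rightharpoonup U^\infty\p v_i$. Hence there is $k_1$, independent of the time, such that the components $|k|\le k_1$ of this limit have $\mathcal L$-norm at least $3c_0(M,\eps)$.

If $\tau^\nu$ is bounded in the frame, let $t_1=\tau^\nu$. Otherwise suppose, say, that $\tau^\nu\to+\infty$. We may assume that the measures $\sum_{|k|\le k_1}|G_k^\nu(t)|_k\,dt$ converge vaguely to a finite measure. Choose $t_1>0$ so that the limit gives mass less than $c_0$ to $[t_1,\infty)$.

Now fix a unit vector of $\mathcal L$ with $C_c^\infty$ components, vanishing for $|k|>k_1$, whose pairing with the weak limit of $\Psi^\nu(t_1)$ exceeds $2c_0$. Let $\phi^{i,\nu}$ be its evolution from time $t_1$, the $k$th component following the flow of $\bA^{k-m_\nu}$. Then
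\[
\frac d{dt}\langle\Psi^\nu,\phi^{i,\nu}\rangle=\langle G^\nu,\phi^{i,\nu}\rangle .
\]
For each fixed $T$, the integral over $[t_1,T]$ is eventually less than $c_0$ in modulus. The integral over $[T,\tau^\nu]$ is arbitrarily small for large $T$, by (4.4) and the decomposition of $G^\nu_k$. This proves (4.3).

\emph{Orthogonality.} At bounded times in a frame $j\ne i$, the vectors $\phi^{i,\nu}$ tend weakly to zero. This is clear if the two frequencies separate. Otherwise it follows from (4.4) if the times separate, and from the support property if only the positions do. All the $\phi^{i,\nu}$ evolve by one unitary flow on $\mathcal L$, so their inner products are constant in time. Evaluating at the initial time of $\phi^{j,\nu}$, we get $\langle\phi^{i,\nu},\phi^{j,\nu}\rangle\to0$.

Finally let $J\ge2$, and choose $\tau^\nu\to t$ in frame 1. Write $\p u^\nu(\tau^\nu)=\p v_1(t)+r^\nu$, so that $\|r^\nu\|^2\le M^2-\|\p v_1(t)\|^2+o(1)$. The sequence $U^\nu\p v_1(t)$ is precompact in $\mathcal L$, as one sees from (2.3)(a) on approximating $\p v_1(t)$ by test functions. So its pairing with $\phi^{2,\nu}$ tends to zero. Now (4.3) gives $c_0\ls\liminf\|r^\nu\|$.
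\end{proof}

Let $\Lambda(M)$ be the supremum of $S(I)$ over all solutions of size at most $M$. \emph{From here to the end of section 6 we suppose that}
\[
M_*=\sup\{M:\Lambda(M)<\infty\}<\infty .
\]
By Corollary (3.4), $M_*>0$. Let $\eps_*$ be the constant of (3.3)(iii) for the size $M_*+1$.

\begin{st}{(4.5) Proposition}
Let $\eta>0$ and $0<\eps\le\eps_*$. For each sufficiently large $K$ there is $R$ with the following property. Let $u$ be a solution on a compact interval, of size at most $M_*+1/R$, with $S=K$. Then any two $\eps$-bubbles have separation at most $R$. If $(t,x,k)$ is one of them, then $u[t]$ is $\eta$-small outside $B(x,R2^{-k})$.
\end{st}

\begin{proof}
Fix $K$ and suppose that $u^\nu$ is a counterexample with $R=\nu$. By (4.2) we can extract a maximal family of $J\le C$ orthogonal sequences of $\eps_*$-bubbles. Every $\eps_*$-bubble is then at bounded separation from one of them. By (3.3)(iii) and (F2),
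\[
K^2\ls1+\limsup_\nu\beta_{\eps_*}(u^\nu)\le1+\sum_i\beta_{\eps_*/2}(v_i)\ls1+\sum_iS(v_i)^2,
\]
with constants independent of $K$.

Let $\eta'>0$ be small. If $K$ is large in terms of $\Lambda\big((M_*^2-\eta'^2)^{1/2}\big)$, then one limit, say $v_1$, has $\|\p v_1(t)\|^2>M_*^2-\eta'^2$ at some time $t$. If $\eta'^2<c(M_*,\eps)$, Proposition (4.2) excludes any sequence of $\eps$-bubbles orthogonal to $z_1^\nu$. So all $\eps$-bubbles remain bounded in frame 1.

At times tending to $t$, the data of $u^\nu$ are eventually within $2\eta'$, in size, of a fixed pair of test functions. By Lemma (A.1) they are $O(\eta')$-small outside a fixed ball. By finite speed the same holds at all bounded times. For $\eta'\ll\eta$ this contradicts the choice of $u^\nu$.
\end{proof}

\begin{st}{(4.6) Definition}
A chain is a solution of size at most $M_*$ on $(\inf t_i,\sup t_i)$, together with $\eps_*$-bubbles $(t_i,x_i,k_i)$, $i\in\Z$, such that, with $\lambda_i=2^{-k_i}$:

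(C1) $\lambda_{i+1}\sim\lambda_i\sim t_{i+1}-t_i$, $\ |x_{i+1}-x_i|\ls\lambda_i$, and $S([t_i,t_{i+1}])\ls1$.

(C2) For every $\eta>0$ there is $R_\eta$ such that, for all $i$ and $t\in[t_i,t_{i+1}]$, the data $u[t]$ are $\eta$-small outside $B(x_i,R_\eta\lambda_i)$, and $2^{-k}\|P_k\p u(t)\|_{L^\infty}\le\eta$ when $|k-k_i|>R_\eta$.
\end{st}

\begin{st}{(4.7) Theorem}
There is a chain defined on $\R$ with all $\lambda_i\le1$, for which the path $x(t)=x_i$, $t\in[t_i,t_{i+1})$, satisfies one of the following.

(N) For some unit vector $\omega_0$, the function $\omega_0\cdot x(t)-t$ is bounded.

(T) For some $\delta,C_1>0$ and all $t,t'$, we have $|x(t)-x(t')|\le(1-\delta)|t-t'|+C_1$.
\end{st}

\begin{proof}
Take solutions of size at most $M_*+o(1)$ with $S\to\infty$. By (3.3)(iii) there is $K_2$ such that $S\ge K_2$ implies $\beta_{\eps_*}\ge1$. Divide the time interval into consecutive pieces with $S=K_2$. Choose an $\eps_*$-bubble in every second piece, and number these from the middle.

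Proposition (4.5) and finite speed give (C1) and (C2) for any fixed range of $i$ and fixed $\eta$, far enough along the sequence, with uniform constants. The lower bound on $t_{i+1}-t_i$ holds because $1\le\beta_{\eps_*}([t_i,t_{i+1}])\ls(t_{i+1}-t_i)/\lambda_i$. A weak limit in the frame of the bubble $i=0$ is therefore a chain. Likewise, weak limits of a chain in the frames of its own bubbles are chains with the same constants. We call these its \emph{limits}.

\emph{Every chain is defined on $\R$.} Suppose that $\sup t_i<\infty$. Then $\lambda_i\to0$ as $i\to\infty$. By (C2) and H\"older's inequality, $\|\p u(t_i)\|_{L^2(B)}\to0$ for each ball $B$. The local energy inequality forces $u$ to be constant, which is absurd. The other endpoint is treated in the same way.

\emph{Every chain has a limit with all $\lambda_i\le1$.} Suppose that $\log\lambda_i\ge2\gamma|i|$ for some $\gamma>0$ and infinitely many $i$, say positive. Take a limit along indices at which $\log\lambda_i-\gamma i$ exceeds its earlier values for $i\ge0$. This limit has $\lambda_{-j}\le e^{-\gamma j}$ for $j\ge0$, so it is not defined on $\R$. Hence $\log\lambda_i-\gamma|i|$ attains a maximum for each $\gamma>0$. A limit along maximizers, as $\gamma\to0$, has $\lambda_i\le1$.

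\emph{The path.} For $i<j$ put $\Delta_{ij}=t_j-t_i-|x_j-x_i|$. There is $C_0$ such that
\[
\Delta_{ij}\ge-C_0(\lambda_i+\lambda_j).
\]
Indeed, otherwise (C2) and finite speed would make $u$ agree with a solution of size $\ll\eps_*$ on a large multiple of $B(x_j,\lambda_j)$ at time $t_j$. There could then be no bubble there. Call $(i,j)$ \emph{timelike} if $\Delta_{ij}>(C_0+1)(\lambda_i+\lambda_j)$, and start from a chain with $\lambda_i\le1$.

Suppose that, for some $K$, each block of $K$ consecutive indices contains a timelike pair. Choose one such pair $(i_l,j_l)$ from each of a succession of blocks. Add the inequalities for the pairs $(i_l,j_l)$ and $(j_l,i_{l+1})$. The total displacement is at most the elapsed time minus $\sum\lambda_{i_l}$. By (C1) this sum is comparable to the elapsed time, so (T) holds.

Otherwise some limit has no timelike pair. The same is true of a further limit with $\lambda_i\le1$, for which $|\Delta_{ij}|\ls1$. Let $\omega_T$ be the direction of $x(T)-x(-T)$. The function $t-\omega_T\cdot x(t)$ is increasing up to a bounded error, and its increment over $[-T,T]$ is bounded. So its oscillation on $[-T,T]$ is bounded independently of $T$. Letting $T\to\infty$ gives (N).
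\end{proof}

\section*{5. Decay of the minimal counterexample}

Let $u$ be the chain of Theorem (4.7). For each $\eta$ and all $t$, the data $u[t]$ are $\eta$-small outside $B(x(t),R_\eta)$.

We recall the radiation field \cite{F}. For $s\in\R$ and $\omega\in\mathbb S^{n-1}$ put
\[
\mathcal Rf(s,\omega)=c_n\int_\R e^{is\rho}|\rho|^{(n-1)/2}\,\tfrac12(1-\Gamma\cdot\omega)\hat f(\rho\omega)\,d\rho,\qquad \hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx .
\]
With the right constant $c_n>0$, this is an isometry of $L^2(\R^n)$ into $L^2(\R\times\mathbb S^{n-1})$. Let $\mathcal T_\pm$ be the Fourier multiplier $\exp(\mp i\pi(n-1)\operatorname{sgn}\rho/4)$ in the variable $s$. By stationary phase and density,
\[
r^{(n-1)/2}(e^{tH}f)(\pm r\omega)-(\mathcal T_\pm\mathcal Rf)(\pm r-t,\omega)\to0\quad\text{in }L^2(dr\,d\omega)\text{ as }t\to\pm\infty.\tag{5.1}
\]

\begin{st}{(5.2) Proposition}
Alternative (N) does not occur.
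\end{st}

\begin{proof}
Fix a small $\eta$, and put $\mathcal O_R=\{\omega_0\cdot x-t>R\}$. For a suitable $R$ and every $t_0$, finite speed gives a global solution of size $O(\eta)$ which equals $u$ on $\mathcal O_R\cap\{t\ge t_0\}$. A weak limit as $t_0\to-\infty$ is a global solution $\tilde u$ of size $O(\eta)$ which equals $u$ on $\mathcal O_R$. Let $c$ be the constant envelope $\sup_ka_k(\tilde u)$.

For any $\eta'>0$, on a smaller half-space and at every time, $\tilde u[t]$ agrees with data of size at most $\eta'$. So by Lemma (2.8), for fixed $k$, the norm of $P_k\p\tilde u(t)$ on the time slices of $\mathcal O_{R'}$ tends to zero as $R'\to\infty$, uniformly in $t$. On the other hand, (5.1) shows that as $t\to-\infty$ a free wave has asymptotically all of its $L^2$ norm in $\mathcal O_{R'}$. By (3.5) we conclude that $c\ls\eta^\theta c$. So $\tilde u$ is constant.

The same argument, with time reversed, applies to $\{\omega_0\cdot x-t<-R\}$. Thus $\p u$ is supported in the slab $|\omega_0\cdot x-t|\le R$. Take an $n$th order finite difference in the direction $\omega_0$, with step $3R$. The translates involved have disjoint supports, so $\|\p u(t)\|_{L^2}\ls_R\|\p u(t)\|$. Hence energy and momentum are finite and conserved. By (F3),
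\[
\frac d{dt}\int(\omega_0\cdot x-t)|\p u|^2\,dx=-\int|\p_tu+\omega_0\cdot\nabla u|^2+|\nabla^\perp u|^2\,dx ,
\]
where $\nabla^\perp$ is the gradient orthogonal to $\omega_0$. The right side is a combination of energy and momentum, so it is constant. The integral on the left is bounded, so this constant is zero. Since $\p u(t)\in L^2$, it follows that $\p u=0$, a contradiction.
\end{proof}

From now on (T) holds, and constants may depend on $\delta$. Put $B=6/\delta$, and let $c'$ be any envelope controlling $\p u$ in $E$ on $\R$.

\begin{st}{(5.3) Lemma}
Let $R\ge C_1$, $K\ge10B$ and $2^kR\ge K$. Suppose that, at both times $t=t_0\pm BR$, the data $u[t]$ agree outside $B(x(t),R)$ with data of size at most $\eta\le\eta_0$ that are controlled by an envelope $c$. Then
\[
|P_k\p u(t_0)|_{k,\{|x-x(t_0)|>KR\}}\ls(\eta^\theta+K^{-n})c_k+(2^kR)^{-n}c'_k .
\]
\end{st}

\begin{proof}
Take $t_0=0$, $x(0)=0$ and $T=BR$. Let $u^\pm$ be the small solutions issued from the given data at times $\pm T$. By (T) and finite speed, $u^\pm=u$ on $\{|x|>|t|-4R\}$ for $\pm t\ge T$. Also $u^+[0]=u^-[0]=u[0]$ for $|x|>2T$. Put $f^\pm=\Psi_k^\pm(0)$. In this proof an \emph{error} is a term whose $L^2$ norm, multiplied by $2^{k(n/2-1)}$, is $\ls(\eta^\theta+K^{-n})c_k$.

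\emph{Neither solution radiates into its exterior cone.} Let $\eta'>0$. For large $t$, the ball $B(x(t),R_{\eta'})$ lies inside $\{|x|<t-4R\}$. So on $\{|x|>t-4R\}$ the data $u^+[t]$ agree with data of size at most $\eta'$. Apply Lemma (2.8) to the difference, with the envelope $C(c+\eta')$, and let $\eta'\to0$. By (3.5) and (5.1), the restriction of $\mathcal T_+\mathcal Rf^+$ to $s>-3R$ is an error. At frequency $2^k$, the operator $\mathcal T_+^{-1}$ has a Schwartz kernel at scale $2^{-k}\le R/K$. So $1_{s>0}\mathcal Rf^+$ is an error. In the same way $1_{s<0}\mathcal Rf^-$ is an error. Consequently
\[
f^+=\mathcal Q(f^+-f^-)+\text{error},\qquad\mathcal Q=\tilde P_k\mathcal R^*1_{s<0}\mathcal R\tilde P_k .
\]

\emph{The difference is localized.} The function $g=u^+(0)-u^-(0)$ is supported in $|x|\le2T$, and $\|g\|_{L^1}\ls\eta T^n$ by Poincar\'e's inequality. For $|x|>3T$, (1.2) gives
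\[
|U^{+,k}-U^{-,k}|\ls\int_{-\infty}^k(|g^h|+|\dot g^h|)\,dh\ls\eta\int_\R\frac{(2^hT)^n}{(1+2^hT)^{2n}}\,dh\ls\eta .
\]
By (3.5) and Lemma (2.8), the restriction of $f^+-f^-$ to $|x|>3T$ is therefore an error.

\emph{The operator $\mathcal Q$ preserves localization.} Rescale to $k=0$, so that $T\ge1$. The norm $\|\langle x/T\rangle^nf\|_{L^2}$ is equivalent to $\sum_{|\alpha|\le n}T^{-|\alpha|}\|\p^\alpha\hat f\|_{L^2}$. On an annulus this may be computed in polar coordinates $(\rho,\omega)$. There $\mathcal Q$ is composed of multiplications by smooth functions and the operator $1_{s<0}$, which is bounded on $L^2$ and commutes with $\p_\rho$ and $\nabla_\omega$. So $\mathcal Q$ is bounded for the weighted norm, uniformly in $T$.

It follows that $f^+$, and with it $P_k\p u^+(0)$, is an error on $|x|>KR$. Apply Lemma (2.8) to $\p u-\p u^+$ to finish.
\end{proof}

\begin{st}{(5.4) Proposition}
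With $a_k$ computed on $\R$, we have $a_k\ls e_k$.
\end{st}

\begin{proof}
Let $c_k=\sup_ja_je_{k-j}$, the least envelope above $a$. Fix a small $\eta$ and a large $K$. We treat first $k\to-\infty$ and then $k\to+\infty$. In either case $\varrho_k$ denotes any quantity bounded by
\[
C(\eta^\theta+K^{-1})c_k+o(1)c_k+C_{\eta,K}e_k ,
\]
where $C$ does not depend on $\eta$ or $K$.

By (C2) and Lemma (A.1), there is $R_0\ge C_1$ such that every $u[t]$ agrees outside $B(x(t),R_0)$ with data of size $O(\eta)$ controlled by $Cc+C_\eta e$. Put $R=\max(R_0,K2^{-k})$ and $T=K^2R$. We claim three things, uniformly on intervals of length $T$:
\begin{enumerate}
\item[(1)] $b_k\to0$;
\item[(2)] $|\Psi_k(t)|_{k,\{|x-x(t)|>KR\}}\le\varrho_k$;
\item[(3)] $(\p_t-H-\bA^h)\Psi_k=G$ for some $h$, with $|G|_{*,k}\le\varrho_k$ and with $\mu\le2^k/K$ in Lemma (4.1).
\end{enumerate}
In both cases (2) follows from (1), Lemma (5.3) and (2.3)(b). We first show that these claims give $a_k\le\varrho_k$.

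Translate so that the interval is $[0,T]$ and $x(0)=0$, and rescale so that the frequency $2^k$ becomes $1$. Let $\chi$ be a bump function equal to $1$ on the unit ball. Let $\phi$ solve the homogeneous equation in (3), with data $\chi(x/KR)\Psi_k(0)$. Then $\|\Psi_k(T)-\phi(T)\|_{L^2}\le\varrho_k$. Put
\[
\Phi=\chi\big((x-x(T))/KR\big)\phi(T),\qquad\ell=x(T)/T .
\]
By (2), $\|\Psi_k(T)-\Phi\|_{L^2}\le\varrho_k$. On the support of $\Phi$ we have $|x/T-\ell|\ls1/K$. So Lemma (4.1) gives $\|(\nabla+\ell H)\Phi\|_{L^2}\le\varrho_k$. But $|\ell|\le1-\delta/2$ and $\|H\Phi\|_{L^2}=\|\nabla\Phi\|_{L^2}$. Hence $\|\nabla\Phi\|_{L^2}\le\varrho_k$. Since $\Psi_k$ has unit frequency, $\|\Psi_k(T)\|_{L^2}\le\varrho_k$. The interval was arbitrary, so (2.3)(b) gives $a_k\le\varrho_k$. With $\eta$ small and $K$ large, this means
\[
a_k\le\tfrac12c_k+C'e_k .\tag{5.5}
\]

\emph{Low frequencies.} Claim (1) follows from (C2), since $\lambda_i\le1$. For (3) take $h=-\infty$. As $T=K^32^{-k}$, (2.6) gives $|G|_{*,k}\ls K^3b_k^2c_k$. Thus (5.5) holds for all $k\le0$, after increasing $C'$. By the definition of $c$, we get $c_k\le\frac12c_k+C''e_k$ for $k\le0$.

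In particular $\|P_k\p u(t)\|_{L^2}\ls\min(2^{3k/4},2^{-k})$. So the energy is finite, conserved and positive. If $\lambda_i\to0$ along a subsequence, (C2) would give $\|P_k\p u(t_i)\|_{L^2}\to0$ for each $k$, and the energy would vanish. Therefore $\lambda_i\sim1$.

\emph{High frequencies.} Now (C2) gives (1). Also $T=K^2R_0$ is fixed, and by (C1) we have $S\le S_0(T)$ on intervals of length $T$. By (3.3)(ii), a multiple of $c_j+\min(1,2^{-10j})$, depending on $T$, controls $\p u$ in $Z$ on such intervals. Choose $m$ with $2^{-m}(1+S_0^2)\le1/K$, and take $h=k-m$. Since $d_k\le S_0^{1-\theta}b_k\to0$, claim (3) follows from (2.5). Thus (5.5) holds for all $k$, and $c_k\ls e_k$.
\end{proof}

\begin{st}{(5.6) Proposition}
The derivatives of $u$ of order at most $4$ are bounded, and
\[
|\p u(t,x)|\ls\langle x-x(t)\rangle^{-3/2},\qquad\sup_t\int\langle x-x(t)\rangle\big(|\p u|^2+|\p^2u|^2\big)\,dx<\infty .
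\]
\end{st}

\begin{proof}
By (5.4), $\p u(t)$ is bounded in $H^{10}\cap C^8$. Time derivatives are then bounded through the equation. Moreover $u=p+\sum_kP_ku$ for a constant $p$, and the series converges uniformly.

Let $\|f\|_{\mathcal B}=\sum_k|P_k\p f|_k$. This is the norm of $\dot B^{n/2}_{2,1}\times\dot B^{n/2-1}_{2,1}$. Let $\chi_R$ be a rescaled bump function equal to $1$ on $B(x(t),R)$ and supported in $B(x(t),2R)$. Multiplication by $\chi_R$ is bounded on this space, uniformly in $R$. Put
\[
\zeta(R)=\sup_t\big\|(1-\chi_R)\big(u[t]-(p,0)\big)\big\|_{\mathcal B}.
\]
The contribution of $P_ku[t]$ is always $O(e_k)$. When $2^kR\ge1$, the decay of the Littlewood-Paley kernels and Leibniz' rule give the better bound
\[
\|(1-\chi_R)P_ku[t]\|_{\mathcal B}\ls|P_k\p u(t)|_{k,\{|x-x(t)|>R/2\}}+(2^kR)^{-n}e_k .\tag{5.7}
\]
By (C2), Lemma (2.8) and dominated convergence, $\zeta(R)\to0$. In particular $p\in N$.

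For large $R$, the pair $\big(\pi(p+(1-\chi_R)(u-p)),\,(1-\chi_{2R})\p_tu\big)$ is a set of data. It equals $u[t]$ outside $B(x(t),4R)$, and it is controlled by a flat envelope of $\ell^1$ norm $O(\zeta(R))$. Apply Lemma (5.3), with radius $4R$, for $2^kR\ge K$. Insert the result in (5.7), with $8KR$ in place of $R$, and use the bound $O(e_k)$ for the other $k$. This gives
\[
\zeta(8KR)\le C\big(\zeta(R)^\theta+K^{-n}\big)\zeta(R)+C(K/R)^\sigma .
\]
Since $n>\sigma$, we can fix $K$ so that the coefficient of $\zeta(R)$ is at most $\frac12(8K)^{-\sigma}$ for all large $R$. Iteration yields
\[
\|\p u(t)\|_{L^n(|x-x(t)|>R)}\ls R^{-\sigma}.
\]
Interpolating with the $C^8$ bound on unit balls, we get $|\p u|\ls\langle x-x(t)\rangle^{-8\sigma/9}$, and $8\sigma/9>3/2$. By H\"older's inequality on dyadic annuli,
\[
\int_{|x-x(t)|>R}|\p u|^2\,dx\ls R^{n-2-2\sigma}=R^{-3/2}.
\]
Interpolation with the $H^{10}$ bound, and the equation, bound the same integral of $|\p^2u|^2$ by $CR^{-27/20}$. Both exponents exceed $1$.
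\end{proof}

\section*{6. Rigidity}

\begin{st}{(6.1) Theorem}
There is no nonconstant wave map on $\R\times\R^n$ satisfying (T) and the conclusions of Proposition (5.6).
\end{st}

\begin{proof}
The centre of energy $\int x|\p u|^2dx\big/\int|\p u|^2dx$ is well defined and stays within a bounded distance of $x(t)$. By (F3) it is an affine function of $t$. So $x(t)=\ell t+O(1)$, and $|\ell|<1$ by (T).

Apply the Lorentz transformation which brings the line $x=\ell t$ to rest, and call the new map $u$ again. Its derivatives up to order $4$ are bounded, and $|\p u|\ls\langle x\rangle^{-3/2}$.

For a bounded function of time, let $\overline f$ be the limit of $T^{-1}\int_0^Tf\,dt$ along a fixed ultrafilter with $T\to\infty$. This mean is translation invariant. For uniformly continuous functions it commutes with spatial integration over compact sets. The Lorentz transformation preserves space-time volume. It maps long tubes about $x=\ell t$ to long tubes about $x=0$, of comparable radius and length. Hence
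\[
0<\int\overline{|\p u|^2}\,dx,\qquad\int\langle x\rangle\,\overline{|\p u|^2+|\p^2u|^2}\,dx<\infty .\tag{6.2}
\]

Let $\mathbb H$ be the Hilbert space obtained from the bounded uniformly continuous functions $\R\to\mathbb C^L$ with the seminorm $(\overline{|f|^2})^{1/2}$. Time translations form a strongly continuous unitary group on $\mathbb H$, with generator $\p_t=i\Omega$. Put $v=\p_tu$. Then $x\mapsto v(\cdot,x)$ is a $C^2$ map into $\mathbb H$. Its values lie in the range of $\Omega$, so they are orthogonal to $\ker\Omega$. Differentiating the wave map equation gives
\[
|\Box v|\ls\langle x\rangle^{-3/2}|\p v|+\langle x\rangle^{-3}|v| .
\]

Put $r=e^s$ and $w(s)=r^{(n-2)/2}v(\cdot,r\,\cdot)\in L^2(\mathbb S^{n-1};\mathbb H)$. Let $\mathsf D^2=-\Delta_{\mathbb S^{n-1}}+(n-2)^2/4$, and define
\[
\mathsf Lw=w''-\mathsf D^2w+e^{2s}\Omega^2w,\qquad\mathcal N(w)^2=|w'|^2+|\mathsf Dw|^2+e^{2s}|\Omega w|^2 ,
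\]
where bars denote the Hilbert norm. Fix any $s_0\in\R$. For $s\ge s_0$, the last inequality and (6.2) become
\[
|\mathsf Lw|\le C(s_0)e^{-s/2}\mathcal N(w),\qquad\int_{s_0}^\infty e^s\mathcal N(w)^2\,ds<\infty .
\]

We apply Lemma (A.2) to $w$ multiplied by a cutoff which vanishes near $s_0$ and equals $1$ for $s\ge s_0+1$. Suppose $\int_{s_0}^\infty e^{2\tau_0s}\mathcal N(w)^2ds$ is finite for some $\tau_0\ge1/2$. The lemma with $\tau=\tau_0+1/2$ shows that it is finite for $\tau_0+1/4$. It is therefore finite for every $\tau_0$. For large $\tau$, the lemma now gives
\[
\tau\int_{s_0+1}^\infty e^{2\varphi-s/2}\mathcal N(w)^2\,ds\le Ce^{2\varphi(s_0+1)}+C\int_{s_0+1}^\infty e^{2\varphi-s}\mathcal N(w)^2\,ds ,
\]
with $C$ independent of $\tau$. Absorb the last term and let $\tau\to\infty$. We find that $w=0$ for $s>s_0+1$. Since $s_0$ was arbitrary, $\overline{|\p_tu|^2}\equiv0$.

Finally, momentum conservation reads $\p_t(\p_tu\cdot\p_ju)=\sum_i\p_iT_{ij}$, where
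\[
T_{ij}=\p_iu\cdot\p_ju-\tfrac12\delta_{ij}(|\nabla u|^2-|\p_tu|^2).
\]
So $\overline{T_{ij}}$ is divergence free, and it is integrable by (6.2). Testing against $x_j\chi(x/R)$ and letting $R\to\infty$ gives
\[
0=\int\sum_i\overline{T_{ii}}\,dx=\Big(1-\frac n2\Big)\int\overline{|\nabla u|^2}\,dx .
\]
This contradicts (6.2).
\end{proof}

\section*{7. Conclusions for the Cauchy problem}

Theorem (4.7), Propositions (5.2) and (5.6), and Theorem (6.1) show that the supposition $M_*<\infty$ is false. This proves the estimate in Theorem (0.1). The rest of that theorem is contained in the next statement.

\begin{st}{(7.1) Theorem}
Let $u$ be a smooth solution with maximal forward interval $[0,T)$, and suppose that $\sup_{t<T}\|\p u(t)\|<\infty$. Then $T=\infty$, and $e^{-tH}\Psi(t)$ converges in $\dot H^{n/2-1}$ as $t\to\infty$. If $u[0]$ equals $(p,0)$ outside a compact set, there is a free wave $u_+$ with $\|\p u(t)-\p u_+(t)\|\to0$.
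\end{st}

\begin{proof}
We know that $S([0,T))<\infty$. By (3.3)(i), $(a_k)\in\ell^2$, so $b_k\to0$ as $k\to\infty$. Then (3.3)(ii) gives $a_k\ls\min(1,2^{-10k})$. So $\p u$ is bounded, and $T=\infty$ by (F1). By (2.5) and (2.7), $\sum_k|P_k(\bA\Psi)|_{*,k}^2<\infty$. This gives the convergence.

In the last case, (3.3)(i) gives $a_k\ls2^{-\theta|k|/2}$. For each $k$, the function $\|P_k\p u(t)\|_{L^\infty}$ is Lipschitz and square integrable in $t$, so it tends to zero. Hence $\sum_k\|P_ku(t)\|_{L^\infty}\to0$, and $U^h(t)\to\mathrm{Id}$ uniformly in $h$ and $x$. Lemma (2.3)(b) at time $t$ gives $\|\Psi(t)-\p u(t)\|\to0$. So $e^{-tH}\p u(t)$ converges. Each of its values is of the form $\p f$, and hence so is the limit.
\end{proof}

\begin{proof}[Proof of Theorem (0.2)]
Suppose first that the data are smooth. Let $c$ be a flat envelope for them with $\|c\|_{\ell^2}\ls M$ and $\sup c_k\ls\eps$. Let $C_0$ be a large absolute constant, and suppose that the size on $[0,t]$ is at most $C_0M$. Then $S([0,t])\le\Lambda(C_0M)$. By (3.3)(i), $C(M)c$ controls $\p u$ in $E$ and $X$, so $b_k+d_k\le C(M)\eps^\theta$. Now (3.1), (2.5) and (2.3)(b) give
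\[
a_k\le|P_k\p u(0)|_k+C(M)\eps^\theta c_k .
\]
For small $\eps$ the size is therefore at most $C_0M/2$. By continuity this bound holds throughout the lifespan, and Theorem (7.1) applies in both time directions.

For general data use the approximations (3.6). They satisfy the hypotheses with $M$ and $\eps$ multiplied by a constant depending only on $M$. Pass to a weak limit by (F2). Uniqueness is (F4).
\end{proof}

\section*{Appendix}

\begin{st}{(A.1) Lemma}
Let $f=g+g'$ be data of size at most $M$, where $g$ is supported in $B(0,R_0)$ and $g'$ has sufficiently small size, at most $\eta$. For $R\ge R(R_0,M,\eta)$ there are data $\tilde f$ of size $O(\eta)$ which equal $f$ outside $B(0,R)$. If an envelope $c$ controls $f$, then $Cc+C_Re$ controls $\tilde f$, with $C$ independent of $R$ and $\eta$.
\end{st}

\begin{proof}
Rescale to $R=1$, so that $R_0$ is as small as we wish. Let $\varphi\ge0$ be a bump function on the unit ball with integral $1$. Let $\rho$ be smooth, with $0\le\rho\le1/10$ and $|\nabla\rho|\le1/2$, equal to $1/10$ for $|x|\le1/4$ and to $0$ for $|x|\ge1/2$. Put
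\[
Jf_0(x)=\int f_0(x+\rho(x)y)\varphi(y)\,dy .
\]
The maps $x\mapsto x+\rho(x)y$ are uniformly smooth diffeomorphisms, equal to the identity for $|x|\ge1/2$. So $\|\nabla Jg_0'\|\ls\eta$. Also $Jg_0$ is the convolution of $g_0$ with a fixed test function, and $\|g_0\|_{L^1}\ls R_0^n\le\eta$. Thus $\|\nabla Jf_0\|\ls\eta$. Poincar\'e's inequality gives $\operatorname{dist}(Jf_0,N)\ls\|\nabla g_0'\|_{L^n}+\|g_0\|_{L^1}\ls\eta$.

Let $\chi$ be smooth, equal to $0$ for $|x|\le1/2$ and to $1$ for $|x|\ge1$. Then $\tilde f=(\pi(Jf_0),\chi f_1)$ takes values in $TN$, has size $O(\eta)$, and equals $f$ for $|x|\ge1$.

It remains to check the envelope. For $k\le0$, the pair $(Jf_0,\chi f_1)-f$ contributes $O(2^{k(n-1)})$, because it is supported in the unit ball. For $k>0$, use the bounds
\[
\|\nabla^aJP_jf_0\|_{L^2}\ls2^{j(a-n/2)}c_j\quad(j>0,\ a\ge0),\qquad\|\nabla^aJP_{\le0}f_0\|_{L^2}\ls1\quad(a\ge n/2),
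\]
and their analogues for $\chi f_1$. Summing as in (2.2) gives $O(c_k+2^{-10k})$. Composition with $\pi$ preserves envelopes. Undoing the scaling replaces $e$ by a translate, which is at most $C_Re$.
\end{proof}

\begin{st}{(A.2) Lemma (Carleman estimate)}
Let $\mathsf D\ge1$ and $\Omega$ be commuting self-adjoint operators on a Hilbert space, and define $\mathsf L$ and $\mathcal N$ as in section 6. Let $w$ be a $C^2$ function with $\mathsf D^2w$, $\Omega^2w$, $\mathsf Dw'$ and $\Omega w'$ continuous. Suppose that $w$ vanishes for $s\le s_0$, takes values in $(\ker\Omega)^\perp$, and satisfies $\int e^s\mathcal N(w)^2ds<\infty$. For $\tau\ge1$ put $\varphi=\tau(s+e^{-(s-s_0)/2})$. Then
\[
\tau\int e^{2\varphi-s/2}\mathcal N(w)^2\,ds\le C(s_0)\int e^{2\varphi}|\mathsf Lw|^2\,ds .
\]
\end{st}

\begin{proof}
Assume that the right side is finite. The spectral projections $1_{|\Omega|\ge\eps}$ commute with $\mathsf L$ and increase to the identity on $(\ker\Omega)^\perp$. So we may suppose that $w$ has spectral support in $|\Omega|\ge\eps$, provided that our constants do not depend on $\eps$.

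For any smooth weight $\varphi$ and $z=e^\varphi w$ we have $e^\varphi\mathsf Lw=\mathsf Sz+\mathsf Az$, where
\[
\mathsf Sz=z''+(\varphi'^2-\mathsf D^2+e^{2s}\Omega^2)z,\qquad\mathsf Az=-2\varphi'z'-\varphi''z .
\]
If $w$ has compact support, integration by parts gives
\[
\int e^{2\varphi}|\mathsf Lw|^2=\int|\mathsf Sz|^2+|\mathsf Az|^2+4\varphi''|z'|^2+(4\varphi'^2\varphi''-\varphi'''')|z|^2+4\varphi'e^{2s}|\Omega z|^2 .\tag{A.3}
\]

To allow for noncompact support, use the weights $\varphi_j=\varphi-(\tau-\frac12)\vartheta(s-j)$. Here $\vartheta$ is smooth and convex, vanishes on $(-\infty,0]$, has slope $1$ near $+\infty$, and satisfies $\tau\vartheta''\le1/100$. Then $\varphi_j\le\min(\varphi,s/2+C_j)$. For large $j$ and $s\ge j$, we have $\varphi_j'\ge1/4$ and $|\varphi_j''|\le1/50$, and the derivatives of $\varphi_j$ are bounded independently of $j$. In that region,
\[
|\mathsf Az|^2\ge\tfrac18|z'|^2-|z|^2,\qquad4\varphi_j'e^{2s}|\Omega z|^2\ge\eps^2e^{2j}|z|^2 .
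\]
So for large $j$ the integrand on the right of (A.3) is nonnegative for $s\ge j$, and we discard that part of the integral.

Apply this to $w$ cut off at $s=l$. As $l\to\infty$, the cutoff errors vanish because $\int e^s\mathcal N(w)^2<\infty$. Then let $j\to\infty$. For $s\ge s_0$ the original weight satisfies $\tau/2\le\varphi'\le\tau$, $\varphi''=\frac\tau4e^{-(s-s_0)/2}$ and $\varphi''''=\varphi''/4$. We obtain
\[
\int|\mathsf Sz|^2+\tau e^{-s/2}\big(|z'|^2+\tau^2|z|^2\big)+\tau e^{2s}|\Omega z|^2\le C(s_0)\int e^{2\varphi}|\mathsf Lw|^2 .
\]

For the remaining term, let $\gamma$ be $e^{-s/2}$ times a cutoff at $s=l$. Pairing $\mathsf Sz$ with $\gamma z$ gives
\[
\int\gamma|\mathsf Dz|^2\le\int\gamma\big(\tau^2|z|^2+e^{2s}|\Omega z|^2+|\mathsf Sz||z|\big)+\tfrac12|\gamma''||z|^2 .
\]
After multiplication by $\tau$, each term on the right is controlled by the previous estimate. Let $l\to\infty$, and use $e^\varphi|w'|\le|z'|+\tau|z|$.
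\end{proof}

\end{document}
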